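\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{Lem}{Lemma}[section]
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\LL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\WW}{\mathcal W}
\newcommand{\sH}{\mathsf H}
\newcommand{\sR}{\mathsf R}
\newcommand{\sT}{\mathsf T}
\newcommand{\One}{\mathbf 1}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{Div}}

\begin{document}

\title[Acoustic Limit in Optimal Scaling]
{The Acoustic Limit in Optimal Scaling for DiPerna--Lions Solutions with Prepared Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

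\begin{abstract}
We prove the acoustic limit for DiPerna--Lions solutions of the Boltzmann equation for every fluctuation size $\delta\to0$, with no relation imposed between $\delta$ and the Knudsen number $\eps$. Earlier results require $\delta=O(\sqrt\eps)$. We work on the three-dimensional torus with cutoff hard potentials. The data must lie within relative entropy $c(\eps/\delta)^3$ of a smooth local Maxwellian, but they may be rough and unbounded. The same estimate gives the compressible Euler limit of these solutions for flows of small fixed amplitude. The conservation defects are controlled by a determinant, to which Serre's compensated integrability applies. The optimal scaling for unprepared data remains open.
\end{abstract}

\maketitle

\section{Introduction}

This paper derives the acoustic system
\begin{equation}\label{acoustic}
\partial_t\rho+\nabla_x\cdot u=0,\qquad
\partial_tu+\nabla_x(\rho+\theta)=0,\qquad
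\tfrac32\partial_t\theta+\nabla_x\cdot u=0
\end{equation}
on $\T^3=\R^3/\mathbb Z^3$ from renormalized solutions of the Boltzmann equation
\begin{equation}\label{BE}
D_tF=\frac1\eps Q(F,F),\qquad F|_{t=0}=F^\ini,\qquad D_t=\partial_t+v\cdot\nabla_x .
\end{equation}
Here $\eps$ is the Knudsen number. We write
\[
\MM_{\rho,u,\theta}=\frac{\rho}{(2\pi\theta)^{3/2}}\exp\Big(-\frac{|v-u|^2}{2\theta}\Big),\qquad M=\MM_{1,0,1},
\]
and we consider densities $F_\eps=M(1+\delta_\eps g_\eps)$. A formal computation shows that, as soon as
\begin{equation}\label{optimal}
\delta_\eps\to0\quad\text{as}\quad\eps\to0,
\end{equation}
the fluctuations $g_\eps$ should converge to
\begin{equation}\label{infmax}
g=\rho+u\cdot v+\tfrac12(|v|^2-3)\,\theta,
\end{equation}
where $(\rho,u,\theta)$ solves \eqref{acoustic}.

Bardos, Golse, and Levermore \cite{BGL93} proposed to justify such limits for the global solutions of DiPerna and Lions \cite{DL}. These solutions are not known to conserve momentum and energy locally. One therefore works with renormalized conservation laws and has to show that their defects vanish. For the acoustic limit this was done in \cite{BGL00} when $\delta_\eps|\log\delta_\eps|=o(\eps)$, and by Golse and Levermore \cite{GL} when $\delta_\eps=o(\sqrt\eps)$, up to a logarithm. The closest earlier work is that of Jiang, Levermore, and Masmoudi \cite{JLM}. Their theorem allows $\delta_\eps=O(\sqrt\eps)$, soft potentials, and bounded domains, and they leave open both \eqref{optimal} and the compressible Euler limit. The exponent $\frac12$ is intrinsic to these proofs: the entropy inequality bounds the defects by $\delta^2/\sqrt\eps$, and this has to be small compared with $\delta$.

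More is known for classical solutions. The Euler limit is due to Nishida \cite{Ni} and Caflisch \cite{Ca}, and Guo, Jang, and Jiang \cite{GJJ} proved the acoustic limit under \eqref{optimal}. The weak--strong uniqueness argument of Lions \cite{Li} compares weak and classical solutions at fixed $\eps$, but its Gronwall factor is of size $e^{C/\eps}$.

Here we obtain the whole range \eqref{optimal} for renormalized solutions with prepared data. We show that every such solution that starts within relative entropy $c(\eps/\delta)^3$ of a smooth Maxwellian of amplitude $\delta$ follows the compressible Euler flow, with constants independent of $\eps$ and $\delta$. Letting $\delta\to0$ gives the acoustic limit. Keeping $\delta$ small and fixed gives the compressible Euler limit. No bound is assumed on the solutions beyond those that come with their construction. The admissible data include densities that are unbounded, that vanish on open sets, or that have no third moment. For unbounded data uniqueness can fail \cite{OA}.

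We use a modulated entropy, in the manner of \cite{BGL00,LiM,SR}, and a relaxation estimate of the type used by Golse and Saint-Raymond \cite{GS}. The new step concerns the part $\Phi\ge0$ of the density that the renormalization discards. We bound the conservation defects, at each point $(t,x)$, by the entropy dissipation and the determinant of the mass--momentum tensor of $\Phi$. This tensor is nonnegative, and its divergence consists of the same defects. Serre's compensated integrability \cite{Se} then bounds the determinant by a superlinear power of the defects, which closes the estimate.

We do not settle the full problem, which asks for the limit under \eqref{optimal} for all data whose entropy relative to $M$ is $O(\delta_\eps^2)$. Our theorem goes beyond \cite{JLM} in the scaling and in the Euler limit, but it does not contain the theorem there. We treat neither boundaries, nor soft potentials, nor unprepared data.

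Section 2 fixes the framework. Section 3 states the results and reduces them to three propositions. Section 4 controls the conservation defects, Section 5 applies compensated integrability, and Section 6 constructs the reference density.

\section{Framework}

We write $\vv=(1+|v|^2)^{1/2}$ and $z=v-v_*$. The letter $\zeta$ denotes any of $1,v_1,v_2,v_3,|v|^2$. Their linear combinations are the collision invariants.

\subsection{Assumptions on the Collision Kernel}

The collision operator is
\[
Q(F,F)=\iint_{\mathbb S^2\times\R^3}(F'F'_*-FF_*)\,b\,d\sigma\,dv_*,\qquad
v',v'_*=\frac{v+v_*}2\pm\frac{|z|}2\sigma .
\]
We assume that $b$ is a cutoff hard potential:
\begin{equation}\label{kernel}
b=|z|^\gamma\,\hat b(\sigma\cdot z/|z|),\qquad 0\le\gamma\le1,
\end{equation}
where $\hat b$ is even, bounded, positive almost everywhere, and normalized by $\int\hat b\,d\sigma=1$. This includes hard spheres. The measures $d\mu=b\,d\sigma\,dv_*dv$ and $d\mu_0=\hat b\,d\sigma\,dv_*dv$ are invariant under the exchange of the two particles and under the exchange of primed and unprimed velocities. We set
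\begin{gather*}
P=FF_*,\qquad P'=F'F'_*,\qquad r=(P'-P)\log\frac{P'}P,\qquad R(F)=\frac14\int r\,d\mu,\\
\Delta\psi=\psi'+\psi'_*-\psi-\psi_*,\qquad\text{so that}\qquad
\int\psi\,Q(F,F)\,dv=-\frac14\int(P'-P)\,\Delta\psi\,d\mu .
\end{gather*}

Each component of a uniformly distributed $\sigma$ is uniformly distributed on $[-1,1]$, and $\hat b$ is bounded. Hence there is $\kappa_0\in(0,1)$ such that, for every plane $\Pi\subset\R^3$ and all $v\ne v_*$,
\begin{equation}\label{geom}
\int\One_{\{d_\Pi(v')\ge\kappa_0|z|,\ d_\Pi(v'_*)\ge\kappa_0|z|\}}\,\hat b\,d\sigma\ge\frac12,
\qquad d_\Pi=\operatorname{dist}(\cdot,\Pi).
\end{equation}
We also use Grad's spectral gap \cite{Gr}: if $g$ is orthogonal in $L^2(M\,dv)$ to the collision invariants, then
\begin{equation}\label{gap}
\int MM_*|\Delta g|^2d\mu\ge c\int\vv^\gamma g^2M\,dv .
\end{equation}
By translation and dilation this holds uniformly for Maxwellians whose parameters are near $(1,0,1)$.

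\subsection{DiPerna--Lions Theory}

The relative entropy is
\[
H(F|F_0)=\iint\eta(F|F_0)\,dv\,dx,\qquad\eta(a|a_0)=a\log\frac a{a_0}-a+a_0 .
\]
We use the existence theorem in the form given by Lions and Masmoudi.

\begin{Thm}[\cite{DL,LiM}; see {\cite[Theorem 4.1]{LeM}}]\label{exist}
Let $F^\ini\ge0$ satisfy $H(F^\ini|M)<\infty$. There exist $F\ge0$ in $C([0,\infty);\text{\rm w-}L^1(dv\,dx))$ and a measure $W\in L^\infty(dt;\mathrm{Meas}(\T^3))$, with values in the nonnegative symmetric matrices, that have the following properties.
\begin{itemize}
\item $Q(F,F)/(1+F)$ is locally integrable, and
\[
D_t\Gamma(F)=\eps^{-1}\Gamma'(F)Q(F,F),\qquad\Gamma(F)|_{t=0}=\Gamma(F^\ini),
\]
for every $\Gamma\in C^1$ such that $(1+Z)\Gamma'(Z)$ is bounded.
\item In the sense of distributions,
\begin{equation}\label{cons}
\begin{gathered}
\partial_t\!\int F\,dv+\nabla_x\cdot\!\int vF\,dv=0,\\
\partial_t\!\int vF\,dv+\nabla_x\cdot\Big(\int v\otimes v\,F\,dv+W\Big)=0 .
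\end{gathered}
\end{equation}
\item For almost every $t>0$,
\begin{equation}\label{entropy}
H(F(t)|M)+\frac12\int_{\T^3}\tr W(t)+\frac1\eps\int_0^t\!\!\int R(F)\,dx\,dt\le H(F^\ini|M).
\end{equation}
\end{itemize}
\end{Thm}

By a \emph{DiPerna--Lions solution} we mean any $F$ with these properties.

\section{Main Result}

\subsection{Main Theorem}

Fix $T>0$ and $U^\ini=(\rho^\ini,u^\ini,\theta^\ini)\in H^6(\T^3)$. Let $U=(\rho,u,\theta)$ solve \eqref{acoustic} with data $U^\ini$. Let $\bar U=(\bar\rho,\bar u,\bar\theta)$ solve the compressible Euler system
\begin{equation}\label{euler}
\begin{gathered}
\partial_t\bar\rho+\nabla_x\cdot(\bar\rho\bar u)=0,\qquad
\bar\rho(\partial_t+\bar u\cdot\nabla_x)\bar u+\nabla_x(\bar\rho\bar\theta)=0,\\
(\partial_t+\bar u\cdot\nabla_x)\bar\theta+\tfrac23\bar\theta\,\nabla_x\cdot\bar u=0
\end{gathered}
\end{equation}
with data $(1,0,1)+\delta U^\ini$. By the theory of symmetric hyperbolic systems \cite{Ma,GJJ}, for small $\delta$ this solution exists on $[0,T]$ and satisfies
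\begin{equation}\label{eulerbd}
\|\bar U-(1,0,1)\|_{H^6}\le C\delta,\qquad\|\bar U-(1,0,1)-\delta U\|_{H^5}\le C\delta^2 .
\end{equation}
We set $\MM=\MM_{\bar\rho,\bar u,\bar\theta}$ and $H^\ini=H(F^\ini|\MM(0))$. The positive constants $c$ and $C$ depend only on $b$, $T$, and $\|U^\ini\|_{H^6}$.

\begin{Thm}[Uniform Stability]\label{main}
Assume \eqref{kernel}. There are positive constants $\delta_0,c_*,C$, depending only on $b$, $T$, and $\|U^\ini\|_{H^6}$, such that the following holds for all $0<\eps\le1$, all $0<\delta\le\delta_0$, and every DiPerna--Lions solution $F$ of \eqref{BE}. If
\begin{equation}\label{ball}
H^\ini\le c_*(\eps/\delta)^3,
\end{equation}
then
\begin{equation}\label{stab}
\sup_{0\le t\le T}H(F(t)|\MM(t))\le C\,(H^\ini+\eps^2\delta^2).
\end{equation}
Without \eqref{ball}, the estimate \eqref{stab} holds with $Ce^{C\delta^2/\eps}$ in place of $C$.
\end{Thm}

For fixed $\delta$ and $\eps\to0$, this is the compressible Euler limit. For $\delta\to0$ it gives the following.

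\begin{Thm}[Strong Acoustic Limit]\label{acthm}
Let $\delta_\eps>0$ satisfy \eqref{optimal}, and let $F_\eps=M(1+\delta_\eps g_\eps)$ be any family of DiPerna--Lions solutions. Suppose that
\[
H^\ini_\eps=H\big(F^\ini_\eps\,\big|\,\MM_{(1,0,1)+\delta_\eps U^\ini}\big)=o(\delta_\eps^2),
\]
and that either $H^\ini_\eps=o((\eps/\delta_\eps)^3)$ or $\delta_\eps=O(\sqrt\eps)$. Let $g$ be given by \eqref{infmax}. Then for every $T>0$ and all small $\eps$,
\begin{equation}\label{rate}
\sup_{0\le t\le T}\iint\vv^2|g_\eps-g|\,M\,dv\,dx\le C\Big(\eps+\delta_\eps+\frac{\sqrt{H^\ini_\eps}}{\delta_\eps}\Big)\to0 .
\end{equation}
In the second case $C$ also depends on $\sup\delta_\eps^2/\eps$.
\end{Thm}

In particular, for the data $F_\eps^\ini=\MM_{(1,0,1)+\delta_\eps U^\ini}$ the limit holds under \eqref{optimal} alone, with rate $\eps+\delta_\eps$.

\smallskip\noindent{\bf Remark.}
The case $\delta_\eps=O(\sqrt\eps)$ is reached in \cite{JLM} through the weak $L^1$ compactness of $g_\eps^2(1+\delta_\eps^2g_\eps^2)^{-1/2}$. We cannot use this property, because in our setting it does not follow from the entropy bound. Indeed, take $u^\ini=0$ and $\rho^\ini=-\theta^\ini=\psi_n$, where the $\psi_n$ are smooth, have unit $L^2$ norm, and have supports shrinking to a point. These are steady solutions of \eqref{acoustic}. Theorem \ref{acthm} and a diagonal argument give a family with $H(F_\eps^\ini|M)=O(\delta_\eps^2)$ for which the quantity above concentrates.

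\subsection{Proof of the Main Theorem}

The number $\delta_0$ will be decreased finitely many times. We use the weights
\[
w=2e^{|v|^2/100},\qquad N_k=w^kM,\qquad N=N_6 .
\]
Note that $w'w'_*=ww_*$ and $N_k'N'_{k*}=N_kN_{k*}$.

Proposition \ref{refprop} provides a reference density $\bar F=\MM e^\varphi$ that is Lipschitz in $(t,x)$ for each $v$ and has $\varphi|_{t=0}=0$. With $\bar Q=Q(\bar F,\bar F)$ and $E=D_t\bar F-\eps^{-1}\bar Q$, it satisfies
\begin{equation}\label{ref}
\begin{gathered}
|\varphi|\le C\delta\min(\eps w,1),\qquad|D_t\bar F|\le C\delta w\bar F,\\
|E|\le C\eps\delta w\bar F,\qquad\Big|\int\zeta E\,dv\Big|\le C\eps^2\delta .
\end{gathered}
\end{equation}
For small $\delta_0$ we have $e^{2|\varphi|}\le2$ and $N_{-1}\le\bar F\le N_1$. The function $\phi=\log(\bar F/M)$ satisfies $|\phi|\le C\delta\vv^2$.

\smallskip\noindent\emph{The renormalization.}
Set $h=F-\bar F$ and $y=h/N\ge-1$, and define
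\begin{equation}\label{renorm}
\chi=\min(y|y|,1),\qquad
\Phi=N\cdot\begin{cases}|y|^3/3,&y\le1,\\ y-2/3,&y\ge1,\end{cases}\qquad
\tilde h=h-\Phi .
\end{equation}
Thus $\partial\Phi/\partial h=\chi$, and
\begin{equation}\label{elem}
\begin{gathered}
0\le1-\chi\le2\cdot\One_{\{F\le2N\}},\qquad|\tilde h|\le2N\min(|y|,1),\\
0\le\Phi\le\min(Ny^2,F+N),\qquad F\le\Phi+2N .
\end{gathered}
\end{equation}
We write $f=\sqrt F$, $\bar f=\sqrt{\bar F}$, and $\sH(t,x)=\int\eta(F|\bar F)\,dv$. The norms of $L^2(dv)$ and $L^2(\vv^\gamma dv)$ are $\|\cdot\|$ and $\|\cdot\|_\gamma$.

\begin{Lem}\label{entlem}
One has $\|f-\bar f\|^2\le\sH$, $\ \min(y^2,1)\le C(f-\bar f)^2/N$, and
\[
\int\vv^2\Phi\,dv\le C\sH,\qquad\int\vv^2|h|\,dv\le C(\sqrt\sH+\sH).
\]
\end{Lem}

\begin{proof}
The first bound is the classical inequality $(\sqrt a-\sqrt{a_0})^2\le\eta(a|a_0)$. For the second, note that $f+\bar f\le C\sqrt N$ when $y\le1$, and that $f-\bar f\ge(\sqrt2-1)\sqrt N$ when $y\ge1$.

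Next, $\eta(G|1)\ge c(G-1)^2\log(2+G)/(2+G)$ and $\log(N/\bar F)\ge c\vv^2$. Taking $G=F/\bar F$, we see that $\eta(F|\bar F)$ is at least $c\vv^2Ny^2$ when $y\le1$, and at least $c\vv^2F$ when $y\ge1$. This gives the third bound. The fourth follows from $|h|\le|\tilde h|+\Phi$ and $|\tilde h|\le C\sqrt N|f-\bar f|$.
\end{proof}

The function $\tilde h$ is a $C^1$ function of $F$ and $\bar F$ that is constant for $F\ge2N$. The chain rule along almost every characteristic gives
\begin{equation}\label{reneq}
D_t\tilde h=(1-\chi)\big(\eps^{-1}Q-D_t\bar F\big),\qquad Q=Q(F,F).
\end{equation}
By \eqref{crude} below and \eqref{entropy}, the function $\vv^2(1-\chi)Q$ is integrable on $[0,T]\times\T^3\times\R^3$. The conservation defects are the moments $\eps^{-1}\int\zeta(1-\chi)Q\,dv$.

\smallskip\noindent\emph{The modulated entropy.}
Define
\[
\mathcal E(t)=H(F|\bar F)+\iint\phi\,\Phi\,dv\,dx+\frac12\int\tr W .
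\]
By Lemma \ref{entlem}, the middle term is at most $\frac12H(F|\bar F)$ in absolute value. Expanding the logarithm gives
\[
\mathcal E=H(F|M)+\frac12\int\tr W-\iint\phi\,\tilde h\,dv\,dx-H(\bar F|M).
\]
We use \eqref{entropy} for the first two terms and \eqref{reneq} for the third. The derivative of the last is $\iint\phi\,D_t\bar F$. For almost every $t$ this yields
\begin{equation}\label{mod}
\mathcal E(t)+\int_0^t\!\!\int I\,dx\,dt\le2H^\ini,
\end{equation}
where
\[
I=\frac1\eps R(F)+\frac1\eps\int\phi(1-\chi)Q\,dv+\int\Big(\frac{\tilde h}{\bar F}+\phi\chi\Big)D_t\bar F\,dv .
\]

\smallskip\noindent\emph{The discarded part.}
Consider the nonnegative $4\times4$ tensors
\[
\sT_0=\int(1,v)\otimes(1,v)\,\Phi\,dv,\qquad\sT=\sT_0+\begin{pmatrix}0&0\\0&W\end{pmatrix}.
\]
Since $\Phi=F-\bar F-\tilde h$, equations \eqref{cons} and \eqref{reneq} give
\begin{equation}\label{source}
\Div_{t,x}\sT=S,\qquad S=-\int(1,v)\big[\eps^{-1}(1-\chi)Q+\chi D_t\bar F\big]dv .
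\end{equation}
Set
\begin{equation}\label{Theta}
\varrho_\Phi=\int\Phi\,dv,\qquad p=\min_\Pi\int d_\Pi^2\,\Phi\,dv,\qquad
\Theta=\varrho_\Phi^{1/3}p,\qquad\Theta_*=\min(\Theta,\sH),
\end{equation}
where the minimum is over planes. The number $p$ is the least eigenvalue of the centered second-moment matrix of $\Phi$. The determinant of that matrix, multiplied by $\varrho_\Phi$, is $\det\sT_0$. Hence $\Theta\le(\det\sT_0)^{1/3}$.

Proposition \ref{defprop} provides a function $\sR(t,x)\ge0$ such that, almost everywhere,
\begin{align}
I&\ge\frac c\eps\sR-C\Big(\sH+\frac{\delta^2}\eps\Theta_*+\eps^3\delta^2\Big),\label{Ibd}\\
|S|&\le\frac C\eps\big(\sR+\sqrt{\sR\,\Theta_*}\big)+C\sH .\label{Sbd}
\end{align}

\smallskip\noindent\emph{Closing the estimate.}
Let $C_1$ be the constant $C$ of \eqref{Ibd}, and put
\[
X(t)=\int_0^t\!\!\int\Theta_*,\qquad
Z(t)=2H^\ini+C_1\int_0^t\!\!\int(\sH+\eps^3\delta^2)+C_1\frac{\delta^2}\eps X(t).
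\]
These functions are finite, continuous, and nondecreasing. By \eqref{mod} and \eqref{Ibd},
\begin{equation}\label{Zbd}
\operatorname*{ess\,sup}_{[0,t]}\Big(H(F|\bar F)+\int\tr W\Big)+\frac1\eps\int_0^t\!\!\int\sR\le CZ(t).
\end{equation}
Since $\Theta_*\le\sH$, Gronwall's lemma gives, for any data,
\begin{equation}\label{Zexp}
Z(T)\le Ce^{C\delta^2/\eps}(H^\ini+\eps^3\delta^2).
\end{equation}

To remove the exponential, observe that on $[0,t]$ the mass of $\sT$ at almost every time is at most $CZ(t)$, by Lemma \ref{entlem} and \eqref{Zbd}. Also $\int_0^t\!\int|S|\le C(Z+\sqrt{ZX/\eps})$ by \eqref{Sbd}. Proposition \ref{ciprop} therefore gives $X\le CZ^{1/3}(Z+\sqrt{ZX/\eps})$, and so
\begin{equation}\label{Xbd}
X(t)\le CZ(t)^{4/3}+\frac C\eps Z(t)^{5/3}.
\end{equation}
As long as $Z(t)\le(\kappa\eps/\delta)^3$, it follows that
\[
C_1\frac{\delta^2}\eps X\le C(\delta\kappa+\kappa^2)Z\le\tfrac12Z,
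\]
where we have fixed a small constant $\kappa$. Then $Z(t)\le4H^\ini+C\eps^3\delta^2+C\int_0^tZ$, whence
\begin{equation}\label{Zunif}
Z(t)\le C_2(H^\ini+\eps^3\delta^2).
\end{equation}
Under \eqref{ball} the right side is at most $C_2(c_*+\delta_0^5)(\eps/\delta)^3$. Choose $c_*$ and $\delta_0$ so that $C_2(c_*+\delta_0^5)\le\kappa^3/2$. By the continuity of $Z$, the bound \eqref{Zunif} then holds on all of $[0,T]$.

Finally, Young's inequality $h\varphi\le\eta(F|\bar F)+\bar F(e^\varphi-1-\varphi)$ and \eqref{ref} give
\[
H(F|\MM)=H(F|\bar F)+\iint h\varphi+H(\bar F|\MM)\le2H(F|\bar F)+C\eps^2\delta^2 .
\]
With \eqref{Zbd}, \eqref{Zexp}, and \eqref{Zunif}, this proves Theorem \ref{main} for almost every $t$. Weak continuity in time and lower semicontinuity of the entropy extend it to every $t$.

For Theorem \ref{acthm}, apply Lemma \ref{entlem} with $\MM$ in place of $\bar F$. Together with \eqref{stab} it gives $\iint\vv^2|F_\eps-\MM|\le C(\sqrt{H_\eps^\ini}+\eps\delta_\eps)$. By \eqref{eulerbd}, $|\MM-M(1+\delta_\eps g)|\le C\delta_\eps^2N_1$. Dividing by $\delta_\eps$ gives \eqref{rate}. \qed

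\smallskip\noindent{\bf Remark.}
The hypothesis \eqref{ball} is used only to absorb \eqref{Xbd}. For unprepared data $Z$ is of order $\delta^2$, and this absorption requires $\delta\le c\,\eps^{3/5}$. That is why the argument does not reach the full problem.

\section{Control of the Conservation Defects}

\begin{Prop}\label{defprop}
If $\bar F$ satisfies \eqref{ref} and $\delta_0$ is small, then \eqref{Ibd} and \eqref{Sbd} hold for some measurable $\sR\ge0$.
\end{Prop}

Throughout this section $(t,x)$ is a fixed point at which $\sH$ and $R=R(F)$ are finite. In particular $\int\vv^2F\,dv<\infty$. We use the inequalities
\begin{align}
P&\le\Lambda P'+\frac{2r}{\log\Lambda}\qquad(\Lambda\ge2),\label{E1}\\
|P'-P|^2&\le r\max(P,P'),\label{E2}\\
\vv^2|P'-P|&\le Cr+Cw\sqrt{r\min(P,P')} .\label{E3}
\end{align}
The first two are elementary. The third is clear when $|\log(P'/P)|\ge\vv^2/100$, and it follows from \eqref{E2} otherwise.

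For a set $\cS$ of collisions $(\sigma,v,v_*)$, put
\[
\BB(\cS)=\int_\cS\vv^2\One_{\{F\le2N\}}|P'-P|\,d\mu,\qquad
\CC(\cS)=\int_\cS w^2\One_{\{F\le2N\}}\min(P,P')\,d\mu .
\]
We write $\BB$ when $\cS$ is the set of all collisions. By \eqref{E3},
\begin{equation}\label{BC}
\BB(\cS)\le CR+C\sqrt{R\,\CC(\cS)} .
\end{equation}
Using $\min(P,P')\le2NF_*$, we obtain
\begin{equation}\label{crude}
\int\vv^2(1-\chi)|Q|\,dv\le2\BB\le CR+C\Big(R\int\vv F\,dv\Big)^{1/2}.
\end{equation}
The next lemma replaces the density in this bound by $1+\Theta$. The point is that a dense gas with small $\Theta$ lies close to a plane in velocity space, and its fast collisions then produce much entropy.

\begin{Lem}\label{dense}
One has $\BB\le CR+C\sqrt{R(1+\Theta)}$.
\end{Lem}

\begin{proof}
Let $\varrho=\int F\,dv$ and $q(v)=e^{-|v|^2/10}$. We have $\min(P,P')\le\sqrt{PP'}$ and $w^2\sqrt N\le Cq^2$. Hence, for $\ell\ge0$,
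\[
\CC(\{\vv^2\ge\ell\})\le Ce^{-\ell/10}\Big(\int qF_*|z|^{2\gamma-2}d\mu_0\Big)^{1/2}\Big(\int qP'|z|^2d\mu_0\Big)^{1/2}.
\]
The first integral is at most $C\varrho$. The second equals $\int q(v')P|z|^2d\mu_0$. It is at most $C\varrho^2$, because the surface integrals of $q$ over spheres are uniformly bounded. Thus
\begin{equation}\label{tail}
\CC(\{\vv^2\ge\ell\})\le Ce^{-\ell/10}\varrho^{3/2}.
\end{equation}
Taking $\ell=0$ proves the lemma when $\varrho\le\varrho_0$, where $\varrho_0$ is a large constant.

Assume $\varrho>\varrho_0$, so that $\varrho_\Phi\ge\varrho/2$ by \eqref{elem}. Let $d$ be the distance to the optimal plane in \eqref{Theta}, and define $s$ by $\varrho s^2=1+\Theta$. Then $p\le C\varrho^{2/3}s^2$. Put
\[
m_0(a)=\int_{d\ge a}F\,dv,\qquad m_\gamma(a)=\int_{d\ge a}d^\gamma F\,dv,\qquad J(a)=\int_{|z|\ge a}P\,d\mu<\infty .
\]
For $a\ge(\kappa_0/2)^{16}s$ we have
\begin{equation}\label{m0}
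m_0(a)\le p/a^2+C\le C\varrho^{2/3}\le\varrho/2 .
\end{equation}
If $d(v)\ge2a$ and $d(v_*)<a$, then $|z|\ge d(v)/2\ge a$. For the same $a$ it follows that
\begin{equation}\label{mg}
m_\gamma(2a)\le CJ(a)/\varrho .
\end{equation}

Now let $a\ge(\kappa_0/2)^{15}s$. By \eqref{geom}, at least half of $J(a)$ comes from collisions with $d(v'),d(v'_*)\ge\kappa_0|z|$. On these we apply \eqref{E1} with $\Lambda=\varrho^{1/6}$ and exchange primed and unprimed velocities. This gives
\[
J(a)\le\frac{CR}{\log\varrho}+C\varrho^{1/6}m_0(\kappa_0a)\,m_\gamma(\kappa_0a)
\le\frac{CR}{\log\varrho}+C\varrho^{5/6}m_\gamma(\kappa_0a).
\]
We bound the last factor in two ways. First, \eqref{mg} gives
\begin{equation}\label{rec}
J(a)\le\frac{CR}{\log\varrho}+C\varrho^{-1/6}J(\kappa_0a/2).
\end{equation}
Second, $m_\gamma(\kappa_0a)\le m_\gamma(2a)+(2a)^\gamma m_0(\kappa_0a)$. We insert \eqref{m0} and \eqref{mg} and absorb the term $C\varrho^{-1/6}J(a)$, which gives
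\[
J(a)\le\frac{CR}{\log\varrho}+C\varrho^{3/2}a^\gamma .
\]
Starting from $a=s$, apply \eqref{rec} fifteen times and then this last bound. Since $s^\gamma\le C(1+\Theta)$, the result is
\begin{equation}\label{Js}
J(s)\le\frac{CR}{\log\varrho}+\frac{C(1+\Theta)}\varrho .
\end{equation}

Take $\ell=15\log\varrho$. Then $\CC(\{\vv^2\ge\ell\})\le C$ by \eqref{tail}, and
\[
\CC(\{|z|\le s\})\le C\varrho\,s^\gamma\min(s^3,1)\le C\varrho s^2=C(1+\Theta).
\]
These two sets are therefore handled by \eqref{BC}. By \eqref{E2}, the remaining collisions contribute at most $C\ell\min(J(s),\sqrt{RJ(s)})$ to $\BB$. If the first term in \eqref{Js} is the larger, this is at most $CR$. Otherwise it is at most $C\sqrt{R(1+\Theta)}$.
\end{proof}

The following is a variant of the relaxation estimate in \cite{GS}.

\begin{Lem}\label{relax}
There is $c_1>0$ with the following property. If $\|f-\sqrt\MM\|\le c_1$, then there is a Maxwellian $\MM_0=\MM e^\pi$ such that
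\[
\|f-\sqrt{\MM_0}\|_\gamma^2\le CR(F),\qquad\alpha\le C\|f-\sqrt\MM\|,
\]
where $\alpha$ is the norm of the coefficients of the collision invariant $\pi$.
\end{Lem}

\begin{proof}
Minimize $\|f-\sqrt{\MM e^\pi}\|$ over $\pi$ in a small fixed closed ball. On that ball $\|\sqrt{\MM e^\pi}-\sqrt\MM\|$ is comparable to $\alpha$. So the minimizer satisfies the bound on $\alpha$, and it is interior if $c_1$ is small. Consequently $k=f-\sqrt{\MM_0}$ is orthogonal to every $\zeta\sqrt{\MM_0}$. We have
\[
\sqrt{P'}-\sqrt P=\sqrt{\MM_0\MM_{0*}}\,\Delta\big(k/\sqrt{\MM_0}\big)+k'k'_*-kk_*
\]
and $(\sqrt{P'}-\sqrt P)^2\le r/4$. Hence \eqref{gap} gives $\|k\|_\gamma^2\le CR+C\|k\|^2\|k\|_\gamma^2$. The last term is absorbed because $\|k\|\le c_1$.
\end{proof}

\begin{Lem}\label{far}
For each $c_0>0$ there is $c>0$ such that, for small $\delta$, the inequality $\|f-\bar f\|_\gamma\ge c_0$ implies $\sH\ge c$ and $R+\Theta\ge c$.
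\end{Lem}

\begin{proof}
The first claim follows from $(f-\bar f)^2\le|h|$ and Lemma \ref{entlem}. For the second, suppose first that $\|f-\bar f\|\le c_2$ with $c_2$ small. Lemma \ref{relax} gives $c_0\le C\sqrt R+C(c_2+\delta)$, so $R\ge c$ for a suitable $c_2$.

Otherwise $\int|h|\,dv\ge c_2^2$. For $0<\vartheta\le1$ we have
\begin{equation}\label{hPhi}
|h|\le\vartheta N+3\vartheta^{-2}\Phi,
\end{equation}
and hence $\varrho_\Phi\ge c$. Suppose that $R+\Theta\to0$ along a sequence of such pairs $(F,\bar F)$. Then $p\to0$. Choose $a\to0$ with $p/a^2\to0$, and let $\Sigma$ be the slab of half-width $a$ about the optimal plane. Then $\int_{\Sigma^c}\Phi\to0$ and $\int_\Sigma N\to0$. By \eqref{hPhi} and \eqref{elem},
\[
\int_{\Sigma^c}|F-\bar F|\,dv\to0,\qquad\int_\Sigma F\,dv\ge c .
\]
Let $\cS$ be the set of collisions with $v_*\in\Sigma$, with $v,v',v'_*\notin\Sigma$, and with $|z|\ge1$. By \eqref{geom}, $\int_\cS P\,d\mu_0\ge c$. On the other hand,
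\[
\int_\cS P'\,d\mu_0\le\iint_{\Sigma^c\times\Sigma^c}|FF_*-\bar F\bar F_*|\,dv\,dv_*+\int_{v_*\in\Sigma}N_1N_{1*}\,d\mu_0\to0 .
\]
Since $d\mu_0\le d\mu$ on $\cS$, this contradicts \eqref{E1} and $R\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{defprop}]
Let $c_0$ be a small constant, fixed by the requirements of Case 2. In both cases we use the following consequence of \eqref{ref} and Lemma \ref{entlem}:
\begin{equation}\label{chiF}
\int\vv^2|\chi|\,|D_t\bar F|\,dv\le C\delta\,\sH .
\end{equation}

\smallskip\noindent\emph{Case 1: $\|f-\bar f\|_\gamma\ge c_0$.}
Take $\sR=R$. By Lemma \ref{far}, $1\le C(R+\Theta)$ and $1\le C\sH$. Lemma \ref{dense} then gives $\BB\le C(R+\sqrt{R\Theta})$. Also \eqref{crude} and Lemma \ref{entlem} give $\BB\le C(R+\sqrt{R\sH})$. Thus $\BB\le C(R+\sqrt{R\Theta_*})$, and \eqref{Sbd} follows. Moreover $|\int\tilde hD_t\bar F/\bar F\,dv|\le C\delta\le C\sH$. Therefore $I\ge\eps^{-1}(R-C\delta\BB)-C\sH$, and Young's inequality gives \eqref{Ibd}.

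\smallskip\noindent\emph{Case 2: $\|f-\bar f\|_\gamma<c_0$.}
Let $\tilde F=Fe^{-\varphi}$ and take $\sR=R(\tilde F)$. We write $\tilde P,\tilde r$ and $\bar P$ for the quantities associated with $\tilde F$ and $\bar F$. Note that $\tilde P$ is comparable to $P$, that $\Delta\varphi=\log(\bar P'/\bar P)$, and that
\begin{equation}\label{Ptilde}
|P'-P|\le2|\tilde P'-\tilde P|+C|\Delta\varphi|P,\qquad|\Delta\varphi|\le C\delta\min(\eps ww_*,1).
\end{equation}

\smallskip\noindent\emph{Step 1: the relative dissipation.}
Let $G=F/\bar F$ and $\Xi=GG_*$. Then
\[
R+\int\varphi Q\,dv=\frac14\int(P'-P)\log\frac{\Xi'}\Xi\,d\mu,
\]
and the integrand equals
\[
\bar P'\eta(\Xi'|\Xi)+\bar P\eta(\Xi|\Xi')+(\bar P'-\bar P)(\Xi'-\Xi).
\]
Since $\bar P,\bar P'\ge\frac12\MM\MM_*$, the first two terms sum to at least $\frac12\tilde r$. The last term contributes $-\frac12\int(\bar P'-\bar P)\,\Xi\,d\mu$. We add
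\[
\int\frac{h\bar Q}{\bar F}\,dv=\frac12\int(\bar P'-\bar P)(G+G_*-2)\,d\mu
\]
and use $\int(\bar P'-\bar P)\,d\mu=0$. The terms containing $\bar P'-\bar P$ combine into $-\frac12\int(\bar P'-\bar P)(G-1)(G_*-1)\,d\mu$. Hence
\begin{equation}\label{step1}
R+\int\varphi Q\,dv+\int\frac{h\bar Q}{\bar F}\,dv\ge\frac12\sR-C\int|\Delta\varphi|\,|h|\,|h_*|\,d\mu .
\end{equation}
In particular $\sR$ is finite.

\smallskip\noindent\emph{Step 2: the nearest equilibrium.}
Apply Lemma \ref{relax} to $\tilde F$, and put $F_0=\bar Fe^\pi$ and $f_0=\sqrt{F_0}$. For small $c_0$,
\begin{equation}\label{F0}
\begin{gathered}
\|f-f_0\|_\gamma^2\le C\sR,\qquad\alpha^2\le C\min(\sH,c_0^2),\\
F_0\le N_1,\qquad|f_0-\bar f|\le C\alpha\sqrt{N_2}.
\end{gathered}
\end{equation}
Where $F>N_3$, both $f_0$ and $\bar f$ are at most $f/2$. Therefore
\begin{equation}\label{beta}
\beta:=\int_{F>N_3}\vv^\gamma F\,dv\le C\min(\sR,c_0^2).
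\end{equation}

We claim that
\begin{equation}\label{alpha}
\alpha^4\le C(\sR+\Theta_*).
\end{equation}
Since $\alpha^4\le C\sH$, it suffices to show that $\alpha^4\le C\Theta$ when $\sR<\alpha^4$. In that case $\|f-f_0\|\le C\alpha^2$. On the unit ball, $f_0-\bar f$ has $L^2$ norm at least $c\alpha$ and supremum at most $C\alpha$. So $|f_0-\bar f|\ge c\alpha$ on a subset of measure at least $c$. By Chebyshev's inequality and the smallness of $\alpha$, the same holds for $|f-\bar f|$, with smaller constants. On that subset $\Phi\ge c\alpha^3$. Hence $\varrho_\Phi\ge c\alpha^3$ and $p\ge c\alpha^3$, so $\Theta\ge c\alpha^4$.

\smallskip\noindent\emph{Step 3: collisions involving a large value.}
Let $\WW$ be the set of collisions for which $F>N_4$ at one or more of the four velocities. We show that
\begin{equation}\label{wild}
\int_\WW\big(1+\vv^2\One_{\{F\le2N\}}\big)|P'-P|\,d\mu\le C\sR .
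\end{equation}
We may assume $\beta>0$. Put $\ell=3\log(1/\beta)\ge1$, $\lambda=\min(\vv^2,\ell)$, and
\[
\beta_1=\int_{F>N_4}\lambda\vv^\gamma F\,dv\le\ell\beta\le C .
\]

We first prove $\beta_1\le C\sR$. Let $\cS$ be the set of collisions with
\[
F(v)>N_4(v),\qquad|v_*|\le1,\qquad|z|\ge\tfrac12,\qquad|v'|,|v'_*|\ge\kappa_0|z| .
\]
On $\cS$ we have $|z|\ge c\vv$. Since $F$ is close to $\bar F$ in $L^1$, \eqref{geom} gives $\beta_1\le C\int_\cS\lambda P\,d\mu$. Fix $a>0$ so small that $\lambda e^{a\lambda}\le C\min(w,w',w'_*,1/\beta)$ on $\cS$. Applying \eqref{E1} to $\tilde F$ with $\Lambda=2e^{a\lambda}$ gives
\[
\beta_1\le C\sR+C\int_\cS\lambda e^{a\lambda}P'\,d\mu .
\]
We split the last integral into three parts.
\begin{itemize}
\item If $F>N_3$ at both $v'$ and $v'_*$, the contribution is at most $C\beta^{-1}\beta^2$.
\item If $F>N_3$ at just one of them, say $v'$, the integrand is at most $CF'N'_{4*}$. The contribution is at most $C\beta$.
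\item If $F>N_3$ at neither, the integrand is at most $CwN_3N_{3*}\le CFN_{3*}$, with $F>N_4$. The contribution is again at most $C\beta$.
\end{itemize}
By \eqref{beta}, this proves $\beta_1\le C\sR$.

The weight $\bar\lambda=\min(1+|v|^2+|v_*|^2,\ell)$ and the set $\WW$ are invariant under the collision symmetries, and $\lambda\le\bar\lambda\le2\lambda\lambda_*$. If $F\le N_4$ at $v$ and $v_*$ while $F'>N_4'$, then $P\le N_4'N'_{4*}\le F'N'_{4*}$. The same holds with $v'$ and $v'_*$ exchanged. Therefore
\[
\int_\WW\lambda(P+P')\,d\mu\le2\int_\WW\bar\lambda P\,d\mu
\le C\beta_1\int\lambda\vv^\gamma(F+N_4)\,dv\le C\beta_1\le C\sR .
\]
It remains to treat the part of \eqref{wild} where $\vv^2>\ell$ and $F\le2N$. We have
\[
\int_{\vv^2>\ell}w^2NF_*\,d\mu\le Ce^{-\ell/3}=C\beta .
\]
By \eqref{Ptilde} and by \eqref{E3} for $\tilde F$, this part is at most $C(\sR+\sqrt{\sR\beta}+\beta)\le C\sR$. This proves \eqref{wild}.

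\smallskip\noindent\emph{Step 4: the other collisions.}
Where $F\le N_4$ we have
\begin{equation}\label{tame}
N_4|\chi|\le N_4y^2\le Cw^{-4}(f-\bar f)^2 .
\end{equation}
Together with $|\chi|\le1$ and \eqref{F0}, this gives $\chi^2\le Cw^{-4}(f-f_0)^2/N_4+C\alpha^4$ there. Hence
\[
\int_{F\le N_4}w^2N_4|\chi|\,dv\le C\sH,\qquad\int_{F\le N_4}wN_4\chi^2\,dv\le C(\sR+\alpha^4).
\]
Off $\WW$, both $P$ and $P'$ are at most $N_4N_{4*}$. So \eqref{Ptilde} and \eqref{E2} give
\[
|P'-P|\le C\sqrt{\tilde r\,N_4N_{4*}}+C\eps\delta\,ww_*N_4N_{4*}.
\]
By the Cauchy--Schwarz inequality and \eqref{alpha},
\begin{equation}\label{K}
\int_{\WW^c}\vv^2|\chi|\,|P'-P|\,d\mu\le CK,\qquad K:=\sR+\sqrt{\sR\,\Theta_*}+\eps\sH .
\end{equation}
Now write
\[
\int\zeta(1-\chi)Q\,dv=-\frac14\int(P'-P)\,\Delta\big((1-\chi)\zeta\big)\,d\mu .
\]
On $\WW$ we use \eqref{wild}. On $\WW^c$ we use $\Delta((1-\chi)\zeta)=-\Delta(\chi\zeta)$ and \eqref{K}. The same two bounds also control $\int|\chi Q|\,dv$. Thus
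\begin{equation}\label{defect}
\Big|\int\zeta(1-\chi)Q\,dv\Big|+\int|\chi Q|\,dv\le CK .
\end{equation}
With \eqref{chiF}, this proves \eqref{Sbd}.

\smallskip\noindent\emph{Step 5: the remaining terms.}
Put $\phi_0=\log(\MM/M)=\phi-\varphi$. This is a collision invariant with coefficients $O(\delta)$. We have
\begin{equation}\label{split}
\begin{aligned}
\eps I={}&\Big[R+\int\varphi Q+\int\frac{h\bar Q}{\bar F}\Big]+\int\phi_0(1-\chi)Q-\int\varphi\chi Q\\
&-\int\frac{\Phi\bar Q}{\bar F}+\eps\int\frac{\tilde hE}{\bar F}+\eps\int\phi\chi D_t\bar F .
\end{aligned}
\end{equation}
By \eqref{defect} and \eqref{chiF}, the two integrals that follow the bracket and the last integral are at most $C\delta K$ in absolute value.

For the error in \eqref{step1}, note that $\int_{F\le N_3}w\vv|h|\,dv\le C\sqrt\sH$, while $|h|\le F$ where $F>N_3$. Hence \eqref{Ptilde} gives
\[
\int|\Delta\varphi|\,|h|\,|h_*|\,d\mu\le C\eps\delta\sH+C\delta\beta\le C\delta K .
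\]
Next, $|\bar Q|\le C\delta\min(\eps w,1)\vv^\gamma\bar F$. Where $F\le N_4$, \eqref{tame} gives $\Phi\le Cw^{-2}(f-\bar f)^2$, and elsewhere $\Phi\le F$. So $\int\Phi|\bar Q|/\bar F\,dv\le C\delta K$ as well.

Finally, as a function of $f$, the quantity $\tilde h$ has derivative $2f(1-\chi)$, which is at most $C\sqrt N$. At $f=f_0$ it equals $\pi\bar F+O(\alpha^2N_2)$. Therefore
\[
|\tilde h-\pi\bar F|\le C\sqrt N\,|f-f_0|+C\alpha^2N_2 .
\]
By \eqref{ref} and \eqref{F0},
\[
\Big|\int\frac{\tilde hE}{\bar F}\,dv\Big|\le C\eps^2\delta\alpha+C\eps\delta\big(\sqrt\sR+\alpha^2\big)
\le\frac{\sR}{8\eps}+C\sH+C\eps^3\delta^2 .
\]
Inserting these bounds and \eqref{step1} into \eqref{split} gives
\[
\eps I\ge\tfrac38\sR-C\delta K-C\eps\sH-C\eps^4\delta^2 .
\]
For small $\delta_0$, Young's inequality turns this into \eqref{Ibd}.
\end{proof}

\section{Compensated Integrability}

We use the following case of Serre's theorem \cite[Theorem 2.3]{Se}. If $\mathsf B$ is a smooth, compactly supported field of nonnegative symmetric $4\times4$ matrices on $\R^4$, and $\Div\mathsf B$ is its row-wise divergence, then
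\begin{equation}\label{serre}
\int_{\R^4}(\det\mathsf B)^{1/3}\le C\Big(\int_{\R^4}|\Div\mathsf B|\Big)^{4/3}.
\end{equation}

\begin{Prop}\label{ciprop}
Let $0<t\le T$ and $Y>0$. Let $\sT\in L^\infty((0,t);\mathrm{Meas}(\T^3))$ take values in the nonnegative symmetric $4\times4$ matrices, with mass at most $Y$ at almost every time. Suppose that $\Div_{t,x}\sT=S$ is integrable, and that $0\le\sT_0\le\sT$ with $\sT_0$ an integrable function. Then
\[
\int_0^t\!\!\int(\det\sT_0)^{1/3}\le CY^{1/3}\Big(Y+\int_0^t\!\!\int|S|\Big).
\]
\end{Prop}

\begin{proof}
Divide $(0,t)$ into at most $1+T+Y^{-1}\int_0^t\!\int|S|$ intervals $\mathcal J$, each of which satisfies $|\mathcal J|+Y^{-1}\int_{\mathcal J}\!\int|S|\le1$. Extend $\sT$ periodically in $x$. Fix $\xi\in C_c^\infty(\R^3;[0,1])$ equal to $1$ on the unit cube, and take $\omega\in C_c^\infty(\mathcal J;[0,1])$ with $\int|\omega'|\le2$. The measure
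\[
\Div(\omega\xi\sT)=\omega\xi S+\sT\,\nabla_{t,x}(\omega\xi)
\]
has mass at most $CY$.

Apply \eqref{serre} to the mollifications of $\omega\xi\sT$. They dominate those of $\omega\xi\sT_0$, and the determinant is monotone on nonnegative matrices. Fatou's lemma gives $\int(\omega\xi)^{4/3}(\det\sT_0)^{1/3}\le CY^{4/3}$. Let $\omega$ tend to $\One_{\mathcal J}$ and sum over the intervals.
\end{proof}

\section{Construction of the Reference Density}

The reference density is a first-order Hilbert expansion with its initial layer, truncated at large velocities. Such expansions are classical \cite{Ca,La}. We give the construction because we need the particular bounds \eqref{ref}.

\begin{Prop}\label{refprop}
For $0<\eps\le1$ and small $\delta$, there is a density $\bar F=\MM e^\varphi$ on $[0,T]$ that is Lipschitz in $(t,x)$ for each $v$, has $\varphi|_{t=0}=0$, and satisfies \eqref{ref}.
\end{Prop}

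Let $\LL\psi=-\iint M_*\,\Delta\psi\;b\,d\sigma\,dv_*$ be the linearized collision operator. Set
\[
A=v\otimes v-\tfrac13|v|^2\,\mathrm{Id},\qquad B=\tfrac12(|v|^2-5)v,\qquad
|\psi|_a=\sup_ve^{-a|v|^2}|\psi(v)| .
\]

\begin{Lem}\label{semi}
Let $\psi_0$ be a component of $A$ or $B$, and let $\hat\psi(s)=\int_0^se^{-s'\LL}\psi_0\,ds'$. For every $a\in(0,\frac14)$,
\[
|\hat\psi(s)|_a+|\nabla_v\hat\psi(s)|_a+(1+s)|\partial_s\hat\psi(s)|_a\le C_a\qquad(s\ge0).
\]
\end{Lem}

\begin{proof}
Write $\LL=\nu-\mathcal K$, where the collision frequency satisfies $\nu(v)\ge\nu_0>0$. Grad's kernel estimates \cite{Gr}, in the weighted form of \cite[Lemma 3]{Guo}, state that
\[
|\mathcal K\psi(v)|\le C_a\vv^{-1}e^{a|v|^2}|\psi|_a,\qquad
|\mathcal K\psi(v)|\le CM(v)^{-1/2}\|\psi\|_{L^2(Mdv)} .
\]
Using the first for large $v$ and the second for bounded $v$, we get $|\mathcal K\psi|_a\le\frac14\nu_0|\psi|_a+C_a\|\psi\|_{L^2(Mdv)}$. On $(\ker\LL)^\perp$ the semigroup decays exponentially in $L^2(M\,dv)$ by \eqref{gap}. Duhamel's formula then gives $|e^{-s\LL}\psi|_a\le C_ae^{-cs}|\psi|_a$ on that space. This applies to $\psi(s)=e^{-s\LL}\psi_0$.

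For $0<|j|\le1$ put $\psi^j=\psi(s,\cdot+j)$ and $q=(\psi^j-\psi)/|j|$. By the translation invariance of collisions,
\[
\partial_sq+\LL q=\iint\frac{M(v_*+j)-M(v_*)}{|j|}\,\Delta\psi^j\;b\,d\sigma\,dv_* .
\]
The right side is $O(e^{-cs})$ in $|\cdot|_a$, by the bound on $|\psi(s)|_{a/4}$ and the conservation of energy in collisions. The projection of $q$ on $\ker\LL$ is also $O(e^{-cs})$, as one sees by moving the difference quotient onto $\zeta M$. Duhamel's formula for the orthogonal part gives $|q(s)|_a\le C_ae^{-c's}$, uniformly in $j$. Integration in $s$ completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{refprop}]
Let $V=(v-\bar u)/\sqrt{\bar\theta}$ and $\bar\nu=\bar\rho\,\bar\theta^{\gamma/2}$. The operator $\LL_\MM$ obtained by linearizing about $\MM$ acts on functions of $V$ as $\bar\nu\LL$. The Euler equations give
\[
D_t\log\MM=A(V):\nabla_x\bar u+B(V)\cdot\nabla_x\bar\theta/\sqrt{\bar\theta}.
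\]
Define
\[
k_1(s,t,x,v)=-\frac1{\bar\nu}\Big[\hat A(\bar\nu s,V):\nabla_x\bar u+\hat B(\bar\nu s,V)\cdot\nabla_x\bar\theta/\sqrt{\bar\theta}\Big].
\]
Then $k_1|_{s=0}=0$, $\int\zeta\MM k_1\,dv=0$, and $\partial_sk_1+\LL_\MM k_1=-D_t\log\MM$. From now on $s=t/\eps$, and $D_t^\circ$ denotes the transport derivative with $s$ held fixed.

Let $k_0(t,x,\cdot)$ be the collision invariant that vanishes at $t=0$ and solves
\begin{equation}\label{k0}
\int\zeta D_t(\MM k_0)\,dv=-\nabla_x\cdot\int v\,\zeta\,\MM k_1\,dv\qquad\text{for each }\zeta .
\end{equation}
This is a linear symmetric hyperbolic system for the five coefficients of $k_0$. Modulo collision invariants, $v\zeta$ is a combination of $A(V)$ and $B(V)$. So the flux on the right is linear in $(\nabla_x\bar u,\nabla_x\bar\theta)$. Its coefficients are smooth functions of $\bar U$ multiplied by numbers
\[
\int_0^{\bar\nu s}\big(e^{-s'\LL}\psi_0,\psi_1\big)_{L^2(Mdv)}\,ds',
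\]
where $\psi_0$ and $\psi_1$ are components of $A$ or $B$. By the spectral theorem and \eqref{gap}, these numbers and their $\bar\nu$-derivatives are bounded uniformly in $s$. The right side of \eqref{k0} is therefore $O(\delta)$ in $H^4$. Consequently the coefficients of $k_0$ are $O(\delta)$ in $H^4$, and their time derivatives are $O(\delta)$ in $H^3$. With Lemma \ref{semi} and \eqref{eulerbd}, the sum $k=k_0+k_1$ satisfies
\begin{equation}\label{kbd}
|k|+|\partial_sk|+|D_t^\circ k|\le C\delta w^{1/10}.
\end{equation}

The function $\hat F=\MM(1+\eps k)$ has residual
\[
\hat E=D_t\hat F-\eps^{-1}Q(\hat F,\hat F)=\eps\big[D_t^\circ(\MM k)-Q(\MM k,\MM k)\big].
\]
By \eqref{k0}, $\int\zeta\hat E\,dv=0$. Since $w'w'_*=ww_*$, the symmetric bilinear form of $Q$ satisfies
\begin{equation}\label{Qbd}
|Q(\MM g_1,\MM g_2)|\le Cw\MM\qquad\text{whenever }|g_1|,|g_2|\le w^{1/2}.
\end{equation}
Thus $|\hat E|\le C\eps\delta w\MM$.

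Finally set
\[
\bar F=\MM\big(1+\eps k\,\One_{\{\eps w^{1/10}\le1\}}\big).
\]
The cutoff depends only on $v$, so it commutes with $D_t$. For small $\delta$, \eqref{kbd} shows that $\bar F$ is positive and satisfies the first two bounds in \eqref{ref}. On the discarded set $1\le\eps^2w^{1/5}$, so the quantities in \eqref{kbd} are at most $C\eps^2\delta w^{3/10}$ there. Hence
\[
|\hat F-\bar F|\le C\eps^3\delta w^{3/10}\MM,\qquad|D_t(\hat F-\bar F)|\le C\eps^2\delta w\MM .
\]
With \eqref{Qbd} this gives $|E-\hat E|\le C\eps^2\delta w\MM$, which proves the last two bounds in \eqref{ref}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BGL93} C. Bardos, F. Golse, and C. D. Levermore, \emph{Fluid dynamic limits of kinetic equations II: Convergence proofs for the Boltzmann equation}, Comm. Pure Appl. Math. 46 (1993), 667--753.

\bibitem{BGL00} C. Bardos, F. Golse, and C. D. Levermore, \emph{The acoustic limit for the Boltzmann equation}, Arch. Ration. Mech. Anal. 153 (2000), 177--204.

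\bibitem{Ca} R. E. Caflisch, \emph{The fluid dynamic limit of the nonlinear Boltzmann equation}, Comm. Pure Appl. Math. 33 (1980), 651--666.

\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.

\bibitem{GL} F. Golse and C. D. Levermore, \emph{Stokes--Fourier and acoustic limits for the Boltzmann equation: convergence proofs}, Comm. Pure Appl. Math. 55 (2002), 336--393.

\bibitem{GS} F. Golse and L. Saint-Raymond, \emph{The incompressible Navier--Stokes limit of the Boltzmann equation for hard cutoff potentials}, J. Math. Pures Appl. 91 (2009), 508--552.

\bibitem{Gr} H. Grad, \emph{Asymptotic theory of the Boltzmann equation II}, in Rarefied Gas Dynamics, Vol. I, Academic Press, 1963, 26--59.

\bibitem{Guo} Y. Guo, \emph{Decay and continuity of the Boltzmann equation in bounded domains}, Arch. Ration. Mech. Anal. 197 (2010), 713--809.

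\bibitem{GJJ} Y. Guo, J. Jang, and N. Jiang, \emph{Acoustic limit for the Boltzmann equation in optimal scaling}, Comm. Pure Appl. Math. 63 (2010), 337--361.

\bibitem{JLM} N. Jiang, C. D. Levermore, and N. Masmoudi, \emph{Remarks on the acoustic limit for the Boltzmann equation}, Comm. Partial Differential Equations 35 (2010), 1590--1609; arXiv:0903.5086.

\bibitem{La} M. Lachowicz, \emph{On the initial layer and the existence theorem for the nonlinear Boltzmann equation}, Math. Methods Appl. Sci. 9 (1987), 342--366.

\bibitem{LeM} C. D. Levermore and N. Masmoudi, \emph{From the Boltzmann equation to an incompressible Navier--Stokes--Fourier system}, Arch. Ration. Mech. Anal. 196 (2010), 753--809.

\bibitem{Li} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications I, II}, J. Math. Kyoto Univ. 34 (1994), 391--427, 429--461.

\bibitem{LiM} P.-L. Lions and N. Masmoudi, \emph{From the Boltzmann equations to the equations of incompressible fluid mechanics I, II}, Arch. Ration. Mech. Anal. 158 (2001), 173--193, 195--211.

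\bibitem{Ma} A. Majda, \emph{Compressible Fluid Flow and Systems of Conservation Laws in Several Space Variables}, Springer, 1984.

\bibitem{Ni} T. Nishida, \emph{Fluid dynamical limit of the nonlinear Boltzmann equation to the level of the compressible Euler equation}, Comm. Math. Phys. 61 (1978), 119--148.

\bibitem{OA} OpenAI, \emph{Nonuniqueness with local conservation for the hard-sphere Boltzmann equation}, preprint, October 2026, github.com/openai/math.

\bibitem{SR} L. Saint-Raymond, \emph{Hydrodynamic limits: some improvements of the relative entropy method}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 26 (2009), 705--744.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234; arXiv:1705.00331.

\end{thebibliography}

\end{document}
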